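\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\q}{\mathbf q}
\newcommand{\T}{\mathsf T}
\newcommand{\I}{\mathsf I}
\newcommand{\SG}{\mathsf G}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Nul}{\mathcal N}
\newcommand{\Nt}{\widetilde{\mathbf N}}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\ah}{\widehat\alpha}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\dist}{dist}
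\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Values of quadratic forms at $S$-integral points]{A sharp criterion for the asymptotic distribution of values of quadratic forms at $S$-integral points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be any finite set of places of $\QQ$ containing $\infty$, and let $\q$ be an irrational isotropic form of rank $n\ge3$ over $\QQ_S$. We give a necessary and sufficient condition for the number of $S$-integral solutions of $\q(x)\in\I$ in an expanding domain to be asymptotic to the volume, after at most eight rational subspaces are removed. This extends the theorem of Han, Lim and Mallahi-Karai to ternary forms, to quaternary forms with split places, and to the prime $2$.

The result is also new over $\RR$. In signatures $(2,2)$ and $(2,1)$ it replaces the polynomial Diophantine hypotheses of Eskin--Margulis--Mozes and of Kim by the optimal one, which allows exponentially good rational approximation.
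\end{abstract}
\maketitle

\section{Introduction}

By Margulis' solution of the Oppenheim conjecture \cite{Mar}, an irrational indefinite non-degenerate form in $n\ge3$ real variables takes a dense set of values on $\ZZ^n$. This paper concerns the distribution of these values, over $\RR$ and at several places at once.

\subsection{The quantitative Oppenheim conjecture}
One expects the number of $x\in\ZZ^n$ with $\|x\|\le T$ and $q(x)\in(a,b)$ to be asymptotic to the corresponding volume, which has order $T^{n-2}$. Dani and Margulis \cite{DM} proved the lower bound. Eskin, Margulis and Mozes \cite{EMM} proved the upper bound outside the signatures $(2,1)$ and $(2,2)$, and found counterexamples in those signatures.

The two remaining signatures were treated by Eskin, Margulis and Mozes \cite{EMM2} and by Kim \cite{Kim}. Kim and Oh \cite{KO} recently gave a new proof for $(2,2)$. In these works finitely many rational subspaces are removed from the count. It is also assumed that, for some $M$, the distance from $q$ to a rational form $Q$ (a split one, in signature $(2,2)$) is $\gg H(Q)^{-M}$, where $H$ is the height. Liouville forms are therefore not covered.

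\subsection{The $S$-arithmetic setting}
Let $S\ni\infty$ be a finite set of places of $\QQ$; we allow $2\in S$. Put $\QQ_S=\prod_{p\in S}\QQ_p$, and let $\ZZ_S$ be the ring of $S$-integers. We use Euclidean norms at $\infty$, maximum norms at finite places, and the usual Haar measures.

Throughout, $\q=(q_p)_{p\in S}$ is a tuple of non-degenerate isotropic forms in $n\ge3$ variables. It is \emph{irrational}: no single rational form is proportional to every $q_p$. We fix the following data.
\begin{itemize}
\item $\I=\prod I_p$ is the product of a bounded real interval and $p$-adic balls, of measure $|\I|>0$.
\item $\Omega=\prod\Omega_p$, where $\Omega_\infty$ is a star body with positive continuous radial function, and the other $\Omega_p$ are compact open neighbourhoods of $0$.
\end{itemize}
For $\T=(T_p)$, with $T_p\in p^{\ZZ}$ at finite places, let $\T\Omega=T_\infty\Omega_\infty\times\prod_{p<\infty}T_p^{-1}\Omega_p$. Thus $p$-adic norms are multiplied by $T_p$. Write $\|\T\|=\prod T_p$ and $\T^a=(T_p^a)$. The notation $\T\to\infty$ means that every $T_p\to\infty$.

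Let $\omega$ be the product of the Leray measures $dx/dq_p$ on the cones $\{q_p=0\}$, and put $\lambda=\omega(\Omega)$. The volume of $\T\Omega\cap\q^{-1}(\I)$ is asymptotic to $\lambda|\I|\,\|\T\|^{n-2}$.

Borel and Prasad \cite{BP} proved the $S$-arithmetic Oppenheim conjecture. Han, Lim and Mallahi-Karai \cite{HLM} showed that the number of points of $\ZZ_S^n$ in $\T\Omega\cap\q^{-1}(\I)$ is asymptotic to the volume if $2\notin S$ and either $n\ge5$, or $n=4$ and no $q_p$ is split. They call the other forms exceptional. For exceptional forms, Han \cite{Han} proved the formula almost everywhere.

\subsection{Statements of results}
A subspace is \emph{null} for a non-degenerate form in the following cases:
\begin{itemize}
\item $n=3$, and it is an isotropic line or a plane on which the form is degenerate;
\item $n=4$, and it is a plane on which the form vanishes.
\end{itemize}
Accordingly we call the dimension $i$ \emph{critical} if $(n,i)$ is $(3,1)$, $(3,2)$ or $(4,2)$. For $n\ge5$ no subspace is null.

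Let $\Nul(\q)$ be the set of rational subspaces that are null for every $q_p$. It has at most eight elements (Lemma \ref{five}). As in \cite{EMM2,Kim}, we count
\[
\Nt(\T)=\#\Big\{x\in\ZZ_S^n\cap\T\Omega:\ \q(x)\in\I,\ x\notin\textstyle\bigcup_{L\in\Nul(\q)}L\Big\}.
\]
No solution is removed in the cases treated in \cite{HLM}, or when $n=4$ and $0\notin\I$.

For a non-degenerate rational form $Q$, taken up to scalars, let $\Nul(Q)$ be the set of its rational null subspaces. We call $Q$ \emph{split} if $\Nul(Q)\ne\emptyset$. The height $H(Q)$ is the Euclidean norm of the primitive integral coefficient vector. The height $h(L)$ of a rational subspace is that of its primitive Pl\"ucker vector.

For $L$ of critical dimension with Pl\"ucker vector $w$, put
\[
\eps_p(L)=\frac{\|P_p(w)\|_p}{\|w\|_p^2},\qquad
\rho_\T(L)=\prod_{p\in S}\frac1{1+T_p\,\eps_p(L)} .
\]
Here $P_p(w)$ is $q_p(w)$, $q_p^*(w)$ or $wB_pw^{t}$ in the three critical cases respectively. The form $q_p^*$ is dual to $q_p$, and $B_p$ is the Gram matrix of $q_p$; in the last case $w$ is viewed as a skew matrix. The number $\eps_p(L)$ is bounded, and it vanishes exactly when $L$ is null for $q_p$. If $\dim L=n-2$, then $\eps_p(L)\asymp\|q_p|_L\|$.

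\begin{definition}
For split $Q$ and $\T\in[1,\infty)^S$ let
\[
\cc(Q)=\lim_{X\to\infty}\frac{\#\{L\in\Nul(Q):h(L)\le X\}}X,\quad
\cc(Q,\T)=\lim_{X\to\infty}\frac1X\!\sum_{\substack{L\in\Nul(Q)\\h(L)\le X}}\!\rho_\T(L),
\]
and $\Theta(\T)=\log\|\T\|\cdot\sup_Q\cc(Q,\T)$. For $n\ge5$ put $\Theta=0$.
\end{definition}

The set $\Nul(Q)$ consists of the rational points of two conics, and $\cc(Q)$ is the sum of their Peyre constants. By Proposition \ref{conics}, both limits exist and
\begin{equation}\label{cbounds}
H(Q)^{-A}\ll\cc(Q)\ll_\kappa H(Q)^{-\kappa}\qquad(\kappa<1/12),
\end{equation}
where $A$ is an absolute constant.

\begin{theorem}\label{main}
There are $c,C>0$ and $\theta\in(0,\frac12]$ such that, as $\T\to\infty$,
\begin{equation}\label{two}
-o(1)\ \le\ \frac{\Nt(\T)}{\|\T\|^{n-2}}-\lambda|\I|\ \le\ C\,\Theta(\T^\theta)+o(1).
\end{equation}
If $0$ is interior to $\I$, then also
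\begin{equation}\label{excess}
\frac{\Nt(\T)}{\|\T\|^{n-2}}-\lambda|\I|\ \ge\ c\,\Theta(\T^2)-o(1).
\end{equation}
Consequently, the formula
\begin{equation}\label{asym}
\Nt(\T)\sim\lambda|\I|\,\|\T\|^{n-2}\qquad(\T\to\infty)
\end{equation}
holds for all $\I$ and $\Omega$ if and only if $\Theta(\T)\to0$ as $\T\to\infty$.
\end{theorem}

If $n=4$ and no $q_p$ is split, then $\eps_p\gg1$ for all $p$, so $\Theta(\T)\ll\|\T\|^{-1}\log\|\T\|$. Thus we recover the main theorem of \cite{HLM}, now also for $2\in S$.

To make the criterion more concrete, let
\[
\dist_p(\q,Q)=\frac{\|q_p\wedge Q\|_p}{\|q_p\|_p\|Q\|_p}
\]
be the projective distance between the coefficient vectors. Define
\[
\delta_p(\q)=\lim_{r\to0}\ \sup\Big\{\cc(Q)\log\frac1{\dist_p(\q,Q)}:\ Q\text{ split},\ \dist_p(\q,Q)\le r\Big\}\in[0,\infty],
\]
with $\sup\emptyset=0$. Define $\delta(\q)$ in the same way, using $\dist=\max_p\dist_p$.

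\begin{corollary}\label{real}
Let $S=\{\infty\}$ and let $q$ have signature $(2,1)$ or $(2,2)$. Then \eqref{asym} holds for all $\I$ and $\Omega$ if and only if $\delta(q)=0$.

In particular it holds if $\dist(q,Q)\gg\exp(-H(Q)^{1/13})$ for all split $Q$. It fails if $\dist(q,Q)\le\exp(-H(Q)^{A})$ for infinitely many split $Q$.
\end{corollary}

\begin{corollary}\label{Sadic}
Let $n\in\{3,4\}$. Each assertion below is understood for all $\I$ and $\Omega$.
\begin{enumerate}
\item Fix $0<\kappa<1/|S|$. Formula \eqref{asym} holds in the range $\min_pT_p\ge\|\T\|^\kappa$ if and only if $\delta(\q)=0$.
\item It holds with no restriction on $\T$ if $\delta_p(\q)=0$ for all $p\in S$.
\item $\limsup_{\T\to\infty}\Nt(\T)/\|\T\|^{n-2}<\infty$ if and only if all $\delta_p(\q)$ are finite.
\item If $n=4$ and some $q_p$ is not split, then \eqref{asym} holds in the range $T_p\ge(\log\|\T\|)^{2/\theta}$, with no Diophantine condition.
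\end{enumerate}
\end{corollary}

\begin{remark}
The conditions $\Theta\to0$ and $\delta=0$ are optimal. We do not claim this for the exponents $1/13$ and $\theta$. Necessity is proved using intervals around $0$; we do not classify the forms for which \eqref{asym} holds for one given $\I\not\ni0$.
\end{remark}

The proof uses the $\alpha$-functions of \cite{EMM}. A subspace that is very short at time $t$ is traced back to the time at which it became the shortest one of its dimension. Its first moment decays from then on, unless it was almost null at that time. We show that almost null subspaces appear with small probability, apart from the null subspaces of at most two rational forms depending on $t$. These are then counted arithmetically, so that no Diophantine hypothesis is needed.

Several ideas come from earlier work. The comparison of two short subspaces is from \cite{EMM}. The recovery of a rational form from five almost null subspaces appears in \cite{EMM2,Kim,KO}. The plan of combining contraction with an avoidance estimate is due to Kim \cite{Kim}, and our covering argument is a version of the linearization of \cite{DM}.

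\section{Preliminaries}

The letters $c,C$ denote positive constants that may change from line to line. They, and all implied constants, may depend on the fixed data. They never depend on $\T$, on $Q$, or on a varying subspace. We let $\NN=\{0,1,2,\dots\}$.

\subsection{Orthogonal groups}
Write $x=(x_1,y,x_n)$, where $y$ has $n-2$ coordinates. We have $\q=\q^0\circ g$ with $g\in\SG=\SL_n(\QQ_S)$ and
\[
\q^0(x)=x_1x_n+\q'(y).
\]
We may replace $g$ by any element of $\SO(\q^0)g$. We write $\eps_p^0$ for the function $\eps_p$ formed with $\q^0$.

Put $b_p=\varpi_p=p$ at finite places, and $b_\infty=2$, $\varpi_\infty=\frac12$. Then $|\varpi_p|_p=1/b_p$. For $t\in\NN^S$ and $z\in\QQ_S^{n-2}$ define elements of $\SO(\q^0)$ by
\[
a_tx=(\varpi^tx_1,\,y,\,\varpi^{-t}x_n),\qquad
u_zx=\big(x_1,\ y+x_1z,\ x_n-2\q'(y,z)-x_1\q'(z)\big),
\]
where $\q'(\cdot,\cdot)$ is the bilinear form of $\q'$. Put
\[
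G_t(z)=a_tu_zg,\qquad z\in\Z=\prod_p\Z_p=[0,1)^{n-2}\times\prod_{p<\infty}\ZZ_p^{n-2}.
\]
Whenever $t$ is given, $\T$ means $b^t=(b_p^{t_p})$.

For $s\in\NN^S$, the probability space $\Z$ is partitioned into \emph{cells of level $s$}, of the form $z_0+\varpi^s\Z$. On such a cell, for $t\ge s$,
\begin{equation}\label{markov}
G_t(z_0+\varpi^sz')=a_{t-s}u_{z'}G_s(z_0)\qquad(z'\in\Z).
\end{equation}
A \emph{cube} is a cell of level $(l,\dots,l)$.

The next lemma is a standard observation going back to Shah \cite{Shah}.

\begin{lemma}\label{expand}
Fix $p$ and an algebraic representation of $\SO(q_p^0)$. Write $v=v_0+v_1$, where $v_0$ is killed by the Lie algebra and $v_1$ lies in the invariant complement. Then
\[
\sup_{z\in\Z_p}\|a_\tau u_zv\|\gg\|v_0\|+b_p^{\tau}\|v_1\|\qquad(\tau\in\NN).
\]
\end{lemma}

\begin{proof}
By compactness it suffices to show, for $v_1\neq0$, that some $u_zv_1$ has a non-zero component on the weights expanded by $a_1$. Suppose not. Then the span of the $u_zv_1$ has only non-positive weights, and it contains a non-zero vector fixed by all $u_z$. By $\mathfrak{sl}_2$-theory this vector has weight zero and is also fixed by the opposite unipotent group. The two unipotent Lie algebras generate $\mathfrak{so}(q_p^0)$, a contradiction.
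\end{proof}

\subsection{Good functions}
A polynomial of bounded degree over a local field is $(C,c)$-good \cite{KM,KT}. That is, on any ball, the proportion of points where it is at most $\kappa$ times its supremum is $\ll\kappa^c$.

Call $F$ a \emph{gauge} if it is the maximum of boundedly many functions $\prod_p\|f_p(z_p)\|_p$, with $f_p$ vector-valued polynomials of bounded degree. Applying goodness to each factor gives, for a non-zero gauge and any cell $E$,
\begin{equation}\label{good}
\big|\{z\in E:F(z)\le\kappa\,\textstyle\sup_EF\}\big|\ll\kappa^c|E|.
\end{equation}
In particular, the suprema of $F$ on a cube and on its parent are comparable.

\begin{lemma}\label{cover}
Let $K\ge2$, let $(F_\iota)$ be countably many gauges, and let $E_\iota\subset\{F_\iota\le1\}$ be measurable. Suppose that $F_{\iota'}>K$ on $E_\iota$ whenever $\iota'\ne\iota$. Then one of the following holds:
\begin{enumerate}
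\item $|\bigcup E_\iota|\ll K^{-c}$;
\item exactly one $E_\iota$ is non-empty, and for this index $\sup_\Z F_\iota\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $z\in E_\iota$ take the largest cube containing $z$ on which $F_\iota\le K$. It meets no other $E_{\iota'}$. If one of these cubes is $\Z$, then (2) holds. Otherwise $F_\iota$ exceeds $K$ somewhere on the parent, so \eqref{good} shows that $E_\iota$ fills a proportion $\ll K^{-c}$ of the cube. The maximal cubes among those chosen are disjoint and cover $\bigcup E_\iota$.
\end{proof}

\section{The $S$-arithmetic geometry of numbers}

\subsection{The $\alpha$-functions}
For $g\in\GL_n(\QQ_S)$ and a rational subspace $V$ with Pl\"ucker vector $w$, primitive over $\ZZ_S$, put $d(gV)=\prod_p\|g_pw\|_p$. Define
\[
\alpha_i(g)=\max_{\dim V=i}\frac1{d(gV)},\qquad \alpha=\max_i\alpha_i,\qquad
\beta_i=\max_{1\le k\le\min(i,n-i)}\sqrt{\alpha_{i-k}\alpha_{i+k}} .
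\]
We can write $g=\bar g\gamma$ with $\gamma\in\GL_n(\ZZ_S)$ and $\bar g_p\in\GL_n(\ZZ_p)$ at all finite places. Then $d(gV)$ is the covolume of $\bar g_\infty(\gamma V\cap\ZZ^n)$.

The following facts therefore reduce to the real case (see \cite[\S5]{EMM} and \cite[\S3]{HLM}). In them $\det g$ is fixed.
\begin{itemize}
\item[(G1)] We have $\alpha_i\gg1$, and we may arrange that $\|\bar g_\infty^{\pm1}\|\ll\alpha(g)^C$.
\item[(G2)] $d(gV)d(gV')\ge d(g(V\cap V'))\,d(g(V+V'))$. Hence if $V'$ realizes $\alpha_i(g)$, then $1/d(gV)\le\beta_i(g)$ for every other $V$ of dimension $i$.
\item[(G3)] If the points $x\in\ZZ_S^n$ with $gx$ in a fixed bounded set span $V$, then their number is $\ll1/d(gV)$.
\end{itemize}

Let $\Gamma=\SL_n(\ZZ_S)$, and let $\mu$ be the invariant probability measure on $\SG/\Gamma$. The function $\alpha$ is proper on $\SG/\Gamma$. For $f\in C_c(\QQ_S^n)$, the Siegel transform $\tilde f(g\Gamma)=\sum_{x\in\ZZ_S^n\setminus0}f(gx)$ satisfies $\int\tilde f\,d\mu=\int f$.

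\subsection{Null subspaces}

\begin{lemma}\label{five}
Let $n\in\{3,4\}$. Suppose that a non-degenerate form over an extension of $\QQ$ vanishes on five distinct rational subspaces of dimension $n-2$. Then the rational forms vanishing on these subspaces make up a line. Consequently $\#\Nul(\q)\le8$.
\end{lemma}

\begin{proof}
The vanishing conditions are linear and rational. Another conic meets a smooth conic in at most four points. Another quadric cuts a smooth quadric surface in a divisor of bidegree $(2,2)$, which contains at most four lines. This proves the first claim. The second follows from irrationality, applied to $\q$ and, when $n=3$, to $\q^*$.
\end{proof}

We use the following case of a theorem of Walsh \cite[Theorem 1.2]{Wa}. A non-degenerate rational ternary form $F$ has
\begin{equation}\label{walsh}
\ll X\,H(F)^{-1/4}\log(2H(F))+1
\end{equation}
projective rational zeros of height at most $X$.

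\begin{proposition}\label{conics}
The limits $\cc(Q)$ and $\cc(Q,\T)$ exist, and \eqref{cbounds} holds. Uniformly in split $Q$, $\T\in[1,\infty)^S$, $X\ge1$ and $p\in S$,
\begin{gather}
\sum_{L\in\Nul(Q),\,h(L)\le X}\rho_\T(L)=\cc(Q,\T)X+O(X^{1-c}),\label{count}\\
\cc(Q,\T)\ll\big(1+T_p\dist_p(\q,Q)\big)^{-c}.\label{cdist}
\end{gather}
\end{proposition}

\begin{proof}
Write $H=H(Q)$, and let $\Sigma(X)$ be the sum in \eqref{count}. We also allow $\T=0$, which corresponds to $\cc(Q)$.

\emph{Step 1: an upper bound.} We claim that for $\kappa<1/12$,
\begin{equation}\label{upH}
\#\{L\in\Nul(Q):h(L)\le X\}\ll XH^{-\kappa}+1 .
\end{equation}
For $n=3$, apply \eqref{walsh} to $Q$ and $Q^*$, and note that $H\ll H(Q^*)^2$.

For $n=4$, choose bounded integral coordinates in which the restrictions of $Q$ to $x_i=0$, $i=1,2,3$, are non-degenerate. Write these restrictions as $c_iF_i$, with $F_i$ primitive. Each coefficient of $Q$ occurs in one of them. Also $Q$ does not vanish on the plane $x_1=x_i=0$, so $c_i/c_1$ is a ratio of coefficients of $F_1$ and $F_i$. Hence $H\ll\max_i H(F_i)^3$.

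A null plane of height at most $X$ meets $x_i=0$ in a zero of $F_i$ of height $\ll X$. Each zero lies on at most two null planes. Now apply \eqref{walsh} to the $F_i$ of largest height.

\emph{Step 2: parametrization.} An isotropic integral form has a zero of size $\ll H^C$ \cite{Cas}. Splitting off hyperbolic planes, we obtain a rational change of variables of height $\ll H^C$ that takes $Q$ to a multiple of $x_1x_3-x_2^2$ or $x_1x_4-x_2x_3$.

Thus $\Nul(Q)$ consists of two families, which we treat separately. Each is parametrized by $u\in\mathbb P^1(\QQ)$ through Pl\"ucker vectors
\[
\varphi(u)=E\,(u_1^2,u_1u_2,u_2^2)^t,
\]
where $E$ is an integer matrix of rank $3$ with entries $\ll H^C$. At each place of $S$ we have $H^{-C}\ll\|\varphi(u)\|/\|u\|^2\ll H^C$. For primitive $u$, the gcd of $\varphi(u)$ divides a fixed integer $D\ll H^C$ and depends only on $u$ modulo $D$. Hence
\[
H^{-C}\|u\|_\infty^2\ll h(\varphi(u))\ll H^C\|u\|_\infty^2 .
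\]
This gives the lower bound in \eqref{cbounds}, once the limit is known to exist.

The map $P_p\circ\varphi$ is a vector of binary quartic forms. Put
\[
Y_p=T_p\|P_p\circ\varphi\|_p,\qquad Y=\max(H,\max_pY_p).
\]
The quartics depend linearly on $q_p$ (or $q_p^*$), through a rational matrix of height $\ll H^C$. Its kernel is the line spanned by $Q$ (or $Q^*$). Moreover $\dist_p(\q^*,Q^*)\asymp\dist_p(\q,Q)$, because $q_p$ is non-degenerate. Cramer's rule therefore gives
\begin{equation}\label{Ydist}
Y_p\gg H^{-C}T_p\dist_p(\q,Q).
\end{equation}

\emph{Step 3: large $Y$.} Suppose $Y_p\ge1$. Factor a coordinate of $P_p\circ\varphi$ of largest norm over $\overline{\QQ}_p$. This shows that the points $u$ with
\[
\|P_p(\varphi(u))\|_p\le Y_p^{-1/2}\|P_p\circ\varphi\|_p\|u\|_p^4
\]
lie in four discs of $\mathbb P^1(\QQ_p)$ of diameter $\ll Y_p^{-1/8}$. Such a disc contains $\ll1+R^2Y_p^{-1/8}$ primitive integer vectors of Euclidean norm at most $R$. At all other points, $\rho_\T\ll H^CY_p^{-1/2}$. So $\Sigma(X)\ll H^CXY_p^{-1/8}+1$. Combining this with \eqref{upH}, we get
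\begin{equation}\label{upY}
\Sigma(X)\ll XY^{-c}+1 .
\end{equation}

\emph{Step 4: small $Y$.} The function $\rho_\T\circ\varphi$ on $\prod_p\mathbb P^1(\QQ_p)$ has Lipschitz constant $\ll Y^C$. Given $0<\eta<1$, divide the primitive vectors into $\ll(Y/\eta)^C$ pieces on which it varies by at most $\eta$. Take each piece to be the intersection of a real sector with a residue class modulo a multiple of $D$.

On a piece, $h(\varphi(u))\le X$ means $\|\varphi(u)\|_\infty\le eX$ for a fixed $e\mid D$. This defines the dilate by $X^{1/2}$ of a fixed semialgebraic region of bounded complexity and diameter $\ll H^C$. Lattice point counting and M\"obius inversion give a constant times $X$, with error $O(H^CX^{2/3})$. Thus
\[
\Sigma(X)=\cc_\eta X+O\big(\eta H^CX+(Y/\eta)^CX^{2/3}\big).
\]
Letting $X\to\infty$ and then $\eta\to0$ shows that the limit exists and equals $\cc_\eta+O(\eta H^C)$. Taking $\eta$ to be a small negative power of $X$ gives
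\[
\Sigma(X)=\cc(Q,\T)X+O(Y^CX^{1-c}).
\]

This proves \eqref{count} when $Y$ is at most a small fixed power of $X$. In the opposite case both $\Sigma(X)$ and $\cc(Q,\T)X$ are $O(X^{1-c})$, by \eqref{upY}. Finally, \eqref{upH} gives the upper bound in \eqref{cbounds}, and \eqref{Ydist} and \eqref{upY} give \eqref{cdist}.
\end{proof}

By partial summation, uniformly for $1\le X\le X'$,
\begin{equation}\label{logsum}
\sum_{L\in\Nul(Q),\ X<h(L)\le X'}\frac{\rho_\T(L)}{h(L)}=\cc(Q,\T)\log\frac{X'}X+O(X^{-c}).
\end{equation}

\section{Passage to homogeneous dynamics}

We use two dynamical results, which are proved in Sections \ref{s:equi} and \ref{s:int}. Put
\[
\ah_t(z)=\max\{1/d(G_t(z)V):\ V\ne0\text{ rational},\ V\notin\Nul(\q)\}.
\]

\begin{theorem}\label{equi}
As $t\to\infty$, the distribution of $(z,G_t(z)\Gamma)$, for $z$ uniform in $\Z$, converges weakly to $dz\times\mu$.
\end{theorem}

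\begin{theorem}\label{cusp}
For all $t\in\NN^S$ we have $\int_\Z\ah_t\ll1+\Theta(\T^\theta)$. Moreover there is a constant $C$ such that
\[
\limsup_{R\to\infty}\ \limsup_{t\to\infty}\Big(\int_{\{\ah_t>R\}}\ah_t\,dz-C\,\Theta(\T^\theta)\Big)\le0 .
\]
\end{theorem}

Call a non-zero $x\in\ZZ_S^n$ \emph{regular} if it lies in no member of $\Nul(\q)$. By (G3), the number of regular $x$ with $G_t(z)x$ in a fixed bounded set is $\ll\ah_t(z)$. Indeed, if such an $x$ exists, the span of all lattice points in that set is not in $\Nul(\q)$.

The following proposition adapts \cite[\S3]{EMM}. Fix a compact set $\mathscr C\subset\prod_p(\QQ_p^n\setminus0)\times\QQ_S$.

\begin{proposition}\label{shell}
\textup{(a)} For all $t\in\NN^S$, the number of regular $x$ with $\q(x)\in\I$ and $\max(0,\lceil\log_{b_p}\|x\|_p\rceil)=t_p$ for all $p$ is $\ll\|\T\|^{n-2}(1+\Theta(\T^\theta))$.

\textup{(b)} There are $C,a>0$ with the following property. For each continuous $\Psi$ supported in $\mathscr C$ with $0\le\Psi\le1$, as $t\to\infty$,
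\begin{align*}
\|\T\|^{2-n}\sum_{x\ \mathrm{regular}}\Psi(\varpi^tx,\q(x))&\le\int\Psi\,d\omega\,d\zeta+C\,\Theta(\T^\theta)+o(1),\\
\|\T\|^{2-n}\sum_{x}{}^{\flat}\ \Psi(\varpi^tx,\q(x))&\ge\int\Psi\,d\omega\,d\zeta-o(1).
\end{align*}
The last sum is over the $x\in\ZZ_S^n$ that lie on no rational hyperplane of height at most $\|\T\|^{2a}$.
\end{proposition}

\begin{proof}
The \emph{chart} of $g$ is the set of $x$ for which $gx=(x_1,y,x_n)$ has $x_1$ invertible and $-y/x_1$ interior to $\Z$. By Witt's theorem and compactness, finitely many charts, with $g$ in the given coset of $\SO(\q^0)$, cover the product of the punctured cones.

(a) Where $t_p$ is large, $\varpi_p^{t_p}x$ is close to the cone. So for one of finitely many $g$ we have, at all such places, $|x_1|_p\asymp T_p$ and $-y/x_1$ in a fixed compact subset of the interior of $\Z_p$. The vector $G_t(z)x$ is bounded when $\|y+x_1z\|_p\le1$ at these places; at the other places any $z_p$ will do. These $z$ form a set of measure $\gg\|\T\|^{2-n}$. Sum over $x$ and apply Theorem \ref{cusp}.

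(b) The part of $\Psi$ away from the cone contributes nothing for large $t$. Using a partition of unity that depends only on $\mathscr C$, we may assume that $\Psi$ is supported over a fixed compact part of one chart.

Fix $\chi\in C_c(\QQ_S^{n-2})$ with $\chi\ge0$ and $\int\chi=1$. With $|\cdot|_S=\prod_p|\cdot|_p$, put
\[
f_z(x_1,y,x_n)=\Psi\big(g^{-1}(x_1u_{-z}e_1),\,\q^0(x_1,y,x_n)\big)\,\chi(y)\,|x_1|_S^{n-2}.
\]
These functions are bounded and supported in a compact set, both independently of $\Psi$ and $z$. In the chart, $d\omega=|x_1|_S^{n-3}dx_1\,dz$. Hence $\int_\Z\int f_z\,dx\,dz=\int\Psi\,d\omega\,d\zeta$.

Let $gx=(x_1,y,x_n)$. If $f_z(G_t(z)x)\ne0$, then $y+x_1z$ is bounded. In that case $\varpi^tx_1u_{-z}e_1-\varpi^tgx\to0$ uniformly as $t\to\infty$. Integrating $\chi(y+x_1z)$ over $z$ gives
\[
\|\T\|^{n-2}\int_\Z f_z(G_t(z)x)\,dz=\Psi(\varpi^tx,\q(x))+o(1),
\]
uniformly in $x$. To remove the error, form $f_z$ from $(\Psi-\eta)^+$ or from $\Psi+\eta\Psi_1$, where $\Psi_1$ is a fixed cut-off function equal to $1$ near the support. For large $t$ the left side is then below, respectively above, $\Psi(\varpi^tx,\q(x))$ for all $x$. As $\eta$ is arbitrary, it suffices to estimate $\int_\Z\sum_xf_z(G_t(z)x)\,dz$.

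The sum over regular $x$ is at most
\[
\min\big(\tilde f_z(G_t(z)\Gamma),R\big)+C\,\ah_t(z)\,\mathbf 1_{\{\ah_t>R/C\}} .
\]
Theorems \ref{equi} and \ref{cusp} and Siegel's formula give the upper bound.

For the lower bound choose $p$ with $T_p\ge\|\T\|^{1/|S|}$. Suppose that $f_z(G_t(z)x)\ne0$ and $\ell(x)=0$, where $\ell$ is a linear form of $p$-adic norm $1$. Then
\[
|\ell(g_p^{-1}u_{-z_p}e_1)|_p\ll T_p^{-1}.
\]
The polynomial on the left has norm $\gg1$, so this confines $z$ to a set of measure $\ll T_p^{-c}$. There are $\ll\|\T\|^{2an}$ hyperplanes to exclude. Hence, for small $a$, the restricted sum equals $\tilde f_z(G_t(z)\Gamma)$ outside a set of measure $o(1)$. Apply Theorem \ref{equi} to $\min(\tilde f_z,R)$, and let $R\to\infty$.
\end{proof}

\section{Counting results}

\begin{proof}[Proof of \eqref{two}]
The count is monotone in $T_\infty$. Replacing $\Omega_\infty$ by $r\Omega_\infty$, with $r$ in a fine finite subset of $[1,2]$, we may assume that $\T=b^t$.

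Sort the solutions by $s_p=\max(0,\lceil\log_{b_p}\|x\|_p\rceil)$, and put $k=t-s$. The $k_p$ are bounded below. The definition of $\Theta$ gives
\[
\Theta(b^{\theta s})\ll\|b^k\|^\theta\,\Theta(\T^\theta).
\]
Since $n-2-\theta\ge\frac12$, Proposition \ref{shell}(a) shows that the shells with $\max_p k_p>D$ contribute
\[
\ll2^{-D/2}\|\T\|^{n-2}\big(1+\Theta(\T^\theta)\big).
\]

For each of the finitely many other $k$, apply Proposition \ref{shell}(b) at time $s=t-k$. Use continuous functions that approximate, from above and below, the indicator function of
\[
\big(\varpi^{-k}\Omega\cap\{b_p^{-1}<\|x\|_p\le1\text{ for all }p\}\big)\times\I .
\]
The boundary of this set has measure zero for $\omega\times d\zeta$, and $\mathscr C$ can be chosen independently of $k$.

Since $\omega$ is homogeneous of degree $n-2$, the sum of the main terms, divided by $\|\T\|^{n-2}$, tends to $\lambda|\I|$ as $D\to\infty$. The terms involving $\Theta$ sum to $O(\Theta(\T^\theta))$, uniformly in $D$. This proves the upper bound. It also proves the following form of the lower bound:
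\begin{equation}\label{flat}
\begin{gathered}
\text{at least }(\lambda|\I|-o(1))\|\T\|^{n-2}\text{ solutions lie on}\\
\text{no rational hyperplane of height}\le\|\T\|^a .
\end{gathered}
\end{equation}
These solutions are regular for large $\T$.
\end{proof}

\begin{proof}[Proof of \eqref{excess}]
We may assume $n\le4$. Choose $Q$ with $\cc(Q,\T^2)$ at least half of its supremum. Put $Y=\|\T\|^{a'}$, where $a'=\min(a/3,1/(8|S|))$, and
\[
\mathcal L=\{L\in\Nul(Q):Y<h(L)\le Y^2\}.
\]
By \eqref{upH} and \eqref{logsum},
\begin{equation}\label{Lsum}
\#\mathcal L\ll Y^2,\qquad
\sum_{L\in\mathcal L}\frac{\rho_{\T^2}(L)}{h(L)}\ge c\,\Theta(\T^2)-o(1).
\end{equation}
Each $L\in\mathcal L$ lies in a rational hyperplane of height $\ll Y^2$. So its points are not among those counted in \eqref{flat}.

The set $(L\otimes\QQ_p)\cap T_p\Omega_p\cap q_p^{-1}(I_p)$, where $T_p\Omega_p$ denotes the $p$-component of $\T\Omega$, contains a symmetric convex set (a $\ZZ_p$-lattice if $p<\infty$) of volume
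\[
\gg T_p^{n-2}\big(1+T_p^2\eps_p(L)\big)^{-1}.
\]
Indeed, put $T'=\min(T_p,\eps_p(L)^{-1/2})$. If $\dim L=n-2$, take a ball of radius $cT'$. If $L$ is a plane and $n=3$, then in bounded coordinates $q_p|_L=e_1y_1^2+e_2y_2^2$, with $|e_1|\asymp1$ and $|e_2|\asymp\eps_p(L)$. In this case take $|y_1|\le c$ and $|y_2|\le cT'$.

By van der Corput's form of Minkowski's theorem, $L$ contains at least
\[
c\|\T\|^{n-2}\rho_{\T^2}(L)/h(L)-1
\]
non-zero solutions. A non-zero point lies in at most three members of $\Nul(Q)$. By \eqref{Lsum}, it only remains to discard the points that lie in some $L_0\in\Nul(\q)$.

For large $\T$ we have $L\ne L_0$. So $L\cap L_0$ is zero or a line $\ell$ of height $\ll Y^2$. If $n=4$, these lines contain in total $\ll Y^2\|\T\|=o(\|\T\|^2)$ solutions.

Let $n=3$, choose $p$ with $T_p$ maximal, and call $\ell$ \emph{bad} if $\eps_p(\ell)\le Y^{-10}$. If $L_0$ is a plane, its bad lines are within $O(Y^{-5})$ of the radical of $q_p|_{L_0}$. Distinct lines of height $\ll Y^2$ are $\gg Y^{-4}$ apart. So each $L_0$ contains at most one bad line.

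Remove from $\mathcal L$ the $O(1)$ members that contain a bad line. This changes the sum in \eqref{Lsum} by $O(1/Y)$. Every other line $\ell$ carries $\ll1+\|\T\|Y^5/T_p$ solutions. The total is $\ll Y^2+\|\T\|Y^7/T_p=o(\|\T\|)$.

This proves \eqref{excess}. The final assertion of Theorem \ref{main} follows, because $\Theta$ changes by a bounded factor when the $T_p$ do.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{real} and \ref{Sadic}]
Suppose that $T_p\ge\|\T\|^\kappa$. If $\dist_p(\q,Q)\ge T_p^{-1/2}$, then \eqref{cdist} gives $\cc(Q,\T)\log\|\T\|=o(1)$, uniformly in $Q$. Otherwise $\log\|\T\|\ll\log(1/\dist_p(\q,Q))$.

Use this at the place with the largest $T_p$. Since $\cc(Q,\T)\le\cc(Q)$, we get
\[
\Theta(\T)\ll\max_p\delta_p(\q)+o(1).
\]
If $\min_pT_p\ge\|\T\|^\kappa$, we can use it at all places, and we get $\Theta(\T)\ll\delta(\q)+o(1)$. With \eqref{two}, this proves (2) and the sufficiency in (1) and (3).

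For the converses, note that $\eps_p(L)\ll\dist_p(\q,Q)$ for $L\in\Nul(Q)$. Suppose $\delta(\q)>0$. Take split forms $Q$ with $\dist(\q,Q)\to0$ and $\cc(Q)\log(1/\dist(\q,Q))\gg1$, and choose all $T_p^2\asymp1/\dist(\q,Q)$. Then $\cc(Q,\T^2)\gg\cc(Q)$, so $\Theta(\T^2)\gg1$. Now \eqref{excess} contradicts \eqref{asym}.

Suppose $\delta_p(\q)=\infty$. Then we can choose $Q$ and $T_p\to\infty$ with $T_p^2\dist_p(\q,Q)\le1$ and $\cc(Q)\log T_p\to\infty$. We have
\[
\Theta(\T^2)\gg\cc(Q)\log T_p\prod_{p'\ne p}T_{p'}^{-2}.
\]
This tends to infinity if the other $T_{p'}$ grow slowly enough, which proves (3).

In (4) we have $\eps_p\gg1$ by compactness, so $\Theta(\T^\theta)\ll T_p^{-\theta}\log\|\T\|\to0$. Corollary \ref{real} follows from (1) and \eqref{cbounds}.
\end{proof}

\section{Equidistribution of translated orbits}\label{s:equi}

For odd primes, the analogue of Theorem \ref{equi} for compact orbits is in \cite[\S7]{HLM}. We give a proof valid for all $S$.

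We use the measure classification of Ratner \cite{Ra} and Margulis--Tomanov \cite{MT}, in the form given by Tomanov \cite[Theorem 2]{To}. Let $U\subset\SG$ be generated by one-parameter unipotent subgroups. Then every $U$-invariant ergodic probability measure on $\SG/\Gamma$ is the homogeneous measure on an orbit $hP'\Gamma/\Gamma$. Here $P'$ has finite index in $\mathbf P(\QQ_S)$ for a connected $\QQ$-subgroup $\mathbf P$, and $U\subset hP'h^{-1}$.

\begin{proof}[Proof of Theorem \ref{equi}]
By \eqref{markov}, restricting $z$ to a cell amounts to changing $g$ within $\SO(\q^0)g$. So it suffices to show that every limit $\nu$ of the distributions of $G_t(z)\Gamma$ equals $\mu$. By Proposition \ref{moments} below, $\nu$ is a probability measure. It is invariant under $U=\{u_z:z\in\QQ_S^{n-2}\}$, because $u_\zeta G_t(z)=G_t(z+\varpi^t\zeta)$.

Let $W\subset\mathfrak{sl}_n$ be a rational subspace with primitive Pl\"ucker vector $w$. Put
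\[
A_W(h)=\prod_p\|\Ad(h_p)w\|_p,\quad
B_W(h)=\max_{p,\,e}\|e\wedge\Ad(h_p)w\|_p\prod_{p'\ne p}\|\Ad(h_{p'})w\|_{p'},
\]
where $e$ runs over a basis of $\operatorname{Lie}(U_p)$. Thus $B_W(h)=0$ means that $\Ad(h)W$ contains $\operatorname{Lie}(U)$ at every place. Let $\mathscr S_d$ be the set of points $h\Gamma$ for which this holds for some $W$ of dimension $d$.

Suppose that $\nu\ne\mu$. The group $\SG$ has no proper subgroup of finite index, so the classification gives $\nu(\mathscr S_d)>0$ for some $0<d<n^2-1$. Take $d$ minimal. Choose $R$ and a compact set $\mathscr K\subset\mathscr S_d\setminus\bigcup_{d'<d}\mathscr S_{d'}$ with $\nu(\mathscr K)>0$, such that at each of its points some $W$ of dimension $d$ has $B_W=0$ and $A_W<R$. This $W$ is unique, since the intersection of two such subspaces would have smaller dimension.

Fix a large $K$. On a compact subset of $\SG$, only finitely many $W$ ever satisfy $A_W\le KR$. By compactness and uniqueness, there are $\eta>0$ and an open set $O\supset\mathscr K$ with the following property. At each point of $O$, one $W$ of dimension $d$ has
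\[
F_W:=\max(A_W/R,\ B_W/\eta)<1,
\]
and all others have $F_W>K$.

The functions $F_W(G_t(z))$ are gauges. Along our sequence, $G_t(z)\Gamma\in O$ on a set of measure at least $\nu(\mathscr K)/2$ for large $t$. If $K$ is large enough, Lemma \ref{cover} therefore yields subspaces $W_t$ with
\[
\sup_{z\in\Z}A_{W_t}(G_t(z))\le KR .
\]
By Lemma \ref{expand} the $W_t$ have bounded height. So $W_t=W$ along a subsequence. Since all $t_p\to\infty$, the same lemma shows that $w$ is killed by $\mathfrak{so}(q_p)$ for every $p$.

The annihilator $\mathfrak m$ of $w$ is a rational subalgebra of $\mathfrak{sl}_n$. It is proper, because $W$ is not an ideal. As $\mathfrak{sl}_n/\mathfrak{so}(q_p)$ is irreducible, $\mathfrak m\otimes\QQ_p=\mathfrak{so}(q_p)$ for all $p$. The quadratic forms killed by $\mathfrak m$ thus make up a rational line containing every $q_p$. This contradicts irrationality.
\end{proof}

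\section{Upper bounds for the cusp integrals}\label{s:int}

Until the proof of Theorem \ref{cusp}, we allow any fixed $g\in\GL_n(\QQ_S)$, and $\q=\q^0\circ g$ need not be irrational.

\subsection{A local estimate}
In non-critical dimensions we set $\eps_p^0=1$.

\begin{lemma}\label{local}
There is $\theta\in(0,\frac12]$ with the following property. Let $L\subset\QQ_p^n$ have dimension $0<i<n$ and Pl\"ucker vector $w$. For $\tau\in\NN$ put $T=b_p^\tau$ and $X(z)=\|w\|/\|a_\tau u_zw\|$. Then
\begin{equation}\label{J}
\int_{\Z_p}X\,dz\ll\big(1+T^\theta\eps^0_p(L)\big)^{-1}.
\end{equation}
Moreover $\int X^r\ll T^{-c}$, with constants depending on $r$, if $0<r<1$, or if $r=r_0:=1+\theta/2$ and $i$ is not critical.
\end{lemma}

\begin{proof}
Write $\eps=\eps_p^0(L)$. We first show that for $h\ge1$,
\begin{equation}\label{vol}
\vol\{x\in L:\|x\|\le h,\ |q_p^0(x)|\le C\}\ll h^{n-2}(1+h^2\eps)^{-c}.
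\end{equation}
This is trivial for $i<n-2$. For $i=n-2$ it follows from goodness, since $\|q_p^0|_L\|\asymp\eps$. (When $n\ge5$, no subspace of this dimension is totally isotropic.)

For $i=n-1$, choose bounded coordinates on $L$ in which
\[
q_p^0|_L=ey_1^2-f(y_2,\dots,y_i),\qquad|e|\asymp1 .
\]
Then $\|f\|\asymp\eps$. For $n=3$ this is the formula for the discriminant of the restriction. For $n\ge4$ it holds by compactness, because the restriction to a hyperplane has rank at least $2$. Rescale to the unit ball. For fixed $y_2,\dots,y_i$, the set of $y_1$ with $|ey_1^2-f|\ll h^{-2}$ has measure $\ll h^{-1}(1+h^2|f|)^{-1/2}$. Integrating and using the goodness of $f$ gives \eqref{vol}.

Next, $X(z)$ is a constant multiple of $\vol\{x\in L:\|a_\tau u_zx\|\le1\}$. So
\[
\int X\asymp\int_LM(x)\,dx,\qquad M(x)=|\{z\in\Z_p:\|a_\tau u_zx\|\le1\}| .
\]
If $M(x)>0$, then $|q_p^0(x)|\ll1$ and $\|x\|\ll1+|x_1|\ll T$.

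The last coordinate of $u_zx$ is a polynomial in $z$ of norm $\asymp\|x\|$. Hence $M(x)\ll(T\|x\|)^{-c}$, with $c<1$. Bounded $x$ therefore contribute $O(T^{-c})$.

If $\|x\|\asymp h$ is large, then $|x_1|\asymp h$. The vector $v=y+x_1z$ must satisfy $\|v\|\le1$ and $|q_p^0(x)-q_p'(v)|\ll h/T$. So $M(x)\ll h^{2-n}(h/T)^c$. Summing over dyadic $h$ and using \eqref{vol}, we obtain, for some $0<c'\le c/4$,
\[
\int X\ll T^{-c}+\sum_{1\le h\ll T}(h/T)^c(1+h^2\eps)^{-c'}\ll(1+T^2\eps)^{-c'}.
\]
Since $\eps\ll1$, this gives \eqref{J} with $\theta=2c'$.

The representation $\bigwedge^i\QQ_p^n$ has no invariant vectors. By Lemma \ref{expand} and goodness, $X\le T^{-1/2}$ outside a set of measure $\ll T^{-c}$. H\"older's inequality and $\int X\ll1$ give the claim for $r<1$. For $r=r_0$, use $X\ll T$ and \eqref{J}.
\end{proof}

\subsection{Tracing back the shortest subspace}
Given $t$, let $m=\sum_p t_p$, and choose $p_0$ with $t_{p_0}$ maximal. Join $0$ to $t$ by a path $s(0),\dots,s(m)$ of unit coordinate steps. First take $\lfloor t_{p_0}/2\rfloor$ steps at $p_0$, then all the steps at the other places, and then the remaining steps at $p_0$. With $\tau(j)=t-s(j)$, we have
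\begin{equation}\label{path}
s_{p_0}(j)\ge\frac j{2|S|}-1,\qquad\tau_{p_0}(j)\ge\frac{m-j}{2|S|}-1 .
\end{equation}

For $z$ in the cell $z_0+\varpi^{s(j)}\Z$, put $g_j=G_{s(j)}(z_0)$. By \eqref{markov}, $g_j$ differs by a bounded left factor from $G_{s(j)}(z)$ and from $g_{j-1}$.

Fix $0<i<n$. Let $V_j$ be an $i$-dimensional subspace realizing $\alpha_i(g_j)$, chosen so that it depends only on the cell. Put
\[
X_j=d(g_jV_j)/d(G_t(z)V_j).
\]
By \eqref{markov}, the average of $X_j^r$ over a cell of level $s(j)$ is a product of integrals as in Lemma \ref{local}, with times $\tau_p(j)$.

\begin{lemma}\label{birth}
Let $V$ be a rational subspace of dimension $i$. Then either $1/d(G_t(z)V)\ll\beta_i(g_m)$, or there is $j$ with
\[
V=V_j=V_m\quad\text{and}\quad1/d(G_t(z)V)\ll\beta_i(g_j)X_j .
\]
\end{lemma}

\begin{proof}
If $V\ne V_m$, use (G2). Otherwise let $j$ be minimal with $V=V_j=\dots=V_m$. If $j>0$, then $V\ne V_{j-1}$, and (G2) gives
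\[
1/d(g_jV)\ll1/d(g_{j-1}V)\le\beta_i(g_{j-1})\ll\beta_i(g_j).
\]
If $j=0$, then $1/d(g_0V)\ll1\ll\beta_i(g_0)$.
\end{proof}

\begin{proposition}\label{moments}
The functions $\alpha(G_t(\cdot))$ are bounded in $L^r(\Z)$, uniformly in $t$, for each $0<r<1$. The functions $\beta_i(G_t(\cdot))$ for all $0<i<n$, and $\alpha_i(G_t(\cdot))$ for non-critical $i$, are uniformly bounded in $L^{r_0}(\Z)$.
\end{proposition}

\begin{proof}
If $(r,i)$ is as in the last assertion of Lemma \ref{local}, then Lemma \ref{birth} gives
\begin{equation}\label{rec}
\int\alpha_i(G_t)^r\ll\sum_{j=0}^me^{-c(m-j)}\int\beta_i(g_j)^r\ll\max_{s\le t}\int\beta_i(G_s)^r .
\end{equation}
Suppose that $r<1$, or that $n\ge5$ and $r=r_0$. Then \eqref{rec} holds for all $0<i<n$. Put $M_i=\max_{s\le t}\int\alpha_i(G_s)^r$, which is finite. By Cauchy--Schwarz,
\[
M_i\le C\max_k\sqrt{M_{i-k}M_{i+k}},
\]
with $C>1$ independent of $t$. It follows that $M_iC^{-2i(n-i)}$ cannot attain its maximum at an index $0<i<n$. Since $M_0$ and $M_n$ are constants, all $M_i$ are bounded. This proves the first assertion, and the second for $n\ge5$.

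For $n=3$ we have $\beta_i^2\ll\alpha$ and $r_0/2<1$, which suffices. For $n=4$ the same argument bounds $\beta_1$ and $\beta_3$. Then \eqref{rec} bounds $\alpha_1$ and $\alpha_3$ in $L^{r_0}$. Finally $\beta_2\ll\sqrt{\alpha_1\alpha_3}$.
\end{proof}

\subsection{Avoidance of almost null subspaces}

\begin{proposition}\label{avoid}
Let $n\in\{3,4\}$ and $C_1\ge1$. There is $C_0$ such that the following holds. Let $p\in S$, $s\in\NN^S$, $M=b_p^\sigma$ with $0\le\sigma\le s_p$ an integer, and $0<\eta\le M^{-C_0}$. Call $(z,V)$ \emph{bad} if $V$ is rational of dimension $n-2$ and
\[
d(G_s(z)V)\le C_1,\qquad\eps_p^0(G_s(z)V)\le C_1\eta .
\]
Then, after removing from $\Z$ a set of measure $\ll M^{-c}$, one of the following holds:
\begin{enumerate}
\item there are no bad pairs;
\item a single non-degenerate rational form $Q$ vanishes on $V$ for all bad pairs $(z,V)$, and
\[
H(Q)\ll M^{C_0},\qquad\dist_p(\q,Q)\ll M^{C_0}\eta\,b_p^{-s_p}.
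\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $M$ is large. The exponents $C$ below do not depend on $C_0$, which is chosen last.

Let $s'$ be obtained from $s$ by subtracting $\sigma$ at the place $p$. On a cell $z_0+\varpi^{s'}\Z$, put $g'=G_{s'}(z_0)$. Call the cell \emph{tame} if $\alpha(g')\le M^{1/2}$. By Proposition \ref{moments}, the other cells have total measure $\ll M^{-1/4}$, and we remove them.

Let $\mathcal V$ be the set of $V$ that occur in bad pairs on a given tame cell. By \eqref{markov}, each $V\in\mathcal V$ satisfies
\begin{equation}\label{back}
d(g'V)\ll M,\qquad\eps_p^0(g'V)\ll M^2\eta .
\end{equation}

\emph{Step 1: cells with $\#\mathcal V\le4$.} By Lemma \ref{expand}, the supremum of $d(G_s(z)V)$ over the cell is $\gg M\,d(g'V)\ge M^{1/2}$. By \eqref{good}, each $V$ is bad on a proportion $\ll M^{-c}$ of the cell. We remove these points.

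\emph{Step 2: cells with $\#\mathcal V\ge5$.} Write $g'=\bar g\gamma$ as in (G1), so that $\|\bar g^{\pm1}\|\ll M^C$ at all places. By \eqref{back}, each $\gamma V\cap\ZZ^n$ has a basis of size $\ll M^C$.

The condition that a form vanish on all the $\gamma V$ is thus a system of linear equations with integer coefficients $\ll M^C$. The form $\bar q=q_p^0\circ\bar g_p$ satisfies these equations up to $O(M^C\eta)$. A non-zero minor of the system has $p$-adic absolute value $\gg M^{-C}$. So Cramer's rule gives an exact solution $\hat q$ over $\QQ_p$ with
\[
\|\hat q-\bar q\|\ll M^C\eta .
\]
Since $\|\bar q\|\ll M^C$ and $|\det\bar q|\gg M^{-C}$, the form $\hat q$ is non-degenerate if $C_0$ is large.

By Lemma \ref{five}, the rational solutions form a line. It is spanned by a non-degenerate primitive integral form $\bar Q$, and $H(\bar Q)\ll M^C$ by Cramer's rule. Put $Q=\bar Q\circ\gamma$. This form is primitive over $\ZZ_S$ and vanishes on every $V\in\mathcal V$. We say that the cell \emph{belongs to} $Q$.

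Let $\pi$ be the $\SO(q_p^0)$-equivariant projection on quadratic forms whose kernel is $\QQ_pq_p^0$. For any rational form $Q'$ that is primitive over $\ZZ_S$, put $\Phi_{Q'}(z)=Q'\circ G_{s'}(z)^{-1}$ and
\[
A_{Q'}=\prod_{v\in S}\|\Phi_{Q'}\|_v,\qquad
B_{Q'}=\|\pi\Phi_{Q'}\|_p\prod_{v\ne p}\|\Phi_{Q'}\|_v .
\]
These functions depend only on the line spanned by $Q'$.

The form $\hat q$ is a multiple of $\bar Q$, by a factor of absolute value $\gg M^{-C}$. Hence, on a cell belonging to $Q$, we have $A_Q\ll M^C$ and $B_Q\ll M^C\eta$. We can therefore fix $R=M^C$ so that the gauge
\[
F_Q=R^{-1}\max(A_Q,\,B_Q/\eta)
\]
is at most $1$ on every cell belonging to $Q$.

\emph{Step 3: linearization.} Suppose that at a point of such a cell we also have $F_{Q'}\le M$, with $Q'$ not proportional to $Q$. Then
\[
\prod_{v\in S}\|\Phi_Q\wedge\Phi_{Q'}\|_v\ll A_QB_{Q'}+B_QA_{Q'}\ll R^2M\eta .
\]
On the other hand, $(Q\circ\gamma^{-1})\wedge(Q'\circ\gamma^{-1})$ is a non-zero vector over $\ZZ_S$. The product formula and the bounds on $\bar g$ show that the left side is $\gg M^{-C}$. This is impossible if $C_0$ is large.

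So Lemma \ref{cover} applies with $K=M$, where $E_Q$ is the union of the cells belonging to $Q$. In its first case we remove all the $E_Q$ and obtain (1). In its second case only one $Q$ occurs, and $\sup_\Z F_Q\le M$. Lemma \ref{expand}, applied at each place, then gives
\[
H(Q)\ll\sup A_Q\le RM,\qquad
b_p^{s_p-\sigma}\dist_p(\q,Q)\,H(Q)\ll\sup B_Q\le RM\eta .
\]
Here we used $\dist_p(\q,Q)\asymp\|\pi(Q\circ g_p^{-1})\|_p/\|Q\|_p$. This proves (2).
\end{proof}

\subsection{Proof of Theorem \ref{cusp}}
We may assume that $m$ is large. The non-critical dimensions and the terms $\beta_i(g_m)$ are bounded in $L^{r_0}$, by Proposition \ref{moments}. So we fix a critical $i$ and consider the second alternative in Lemma \ref{birth}.

We claim that there is a family $\mathcal E_t$, either empty or equal to $\Nul(Q_t)$ for one split form $Q_t$, such that for all $j$,
\begin{equation}\label{key}
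\int_{\{V_j\notin\mathcal E_t\}}\beta_i(g_j)X_j\,dz\ll e^{-c\min(j,\,m-j)} .
\end{equation}

Suppose first that $i=n-2$. Write $p=p_0$, $s=s(j)$, $\tau=\tau_p(j)$ and $\eta=b_p^{-\theta\tau/2}$. By \eqref{J}, the average of $X_j$ over a cell of level $s$ is always $\ll1$. It is $\ll\eta$ unless $\eps_p^0(g_jV_j)\le\eta$. By H\"older's inequality and Proposition \ref{moments}, the integral in \eqref{key} is therefore
\begin{equation}\label{holder}
\ll\eta+\big|\{V_j\notin\mathcal E_t,\ \eps_p^0(g_jV_j)\le\eta\}\big|^{1-1/r_0}.
\end{equation}

By (G1) we have $d(g_jV_j)\ll1$. So on the last set $(z,V_j)$ is a bad pair in the sense of Proposition \ref{avoid}, for a fixed $C_1$. Apply that proposition with
\[
\sigma=\lfloor\kappa\min(s_p,\tau)\rfloor,\qquad\kappa=\theta/(8C_0),
\]
where we take $C_0\ge1$. Since $s_p+\tau=t_p$, any form $Q$ that it produces satisfies
\[
H(Q)\ll b_p^{\theta t_p/8},\qquad\dist_p(\q,Q)\ll b_p^{-3\theta t_p/8}.
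\]
Two non-proportional rational forms of this height are at distance $\gg b_p^{-\theta t_p/4}$ from each other. Hence, for large $m$, \emph{the same form is produced for all $j$}.

Let $\mathcal E_t$ be the family of its null subspaces, or $\emptyset$ if no form is produced. The set in \eqref{holder} then has measure $\ll b_p^{-c\sigma}$. Now \eqref{key} follows from \eqref{path}.

Suppose next that $n=3$ and $i=2$. Let $B^0$ be the Gram matrix of $\q^0$, and put $g^\dagger=(B^0)^{-1}(g^t)^{-1}$. Then $\q^0\circ g^\dagger=\q^*$. For $h\in\SO(\q^0)$ and a plane $V$ with annihilator $V^\perp$,
\[
d(hgV)\asymp d(hg^\dagger V^\perp),\qquad\eps_p^0(hgV)\asymp\eps_p^0(hg^\dagger V^\perp).
\]
So the same argument applies, with Proposition \ref{avoid} used for $g^\dagger$. We take $Q_t$ to be dual to the form produced. This proves the claim.

Now fix $D\ge1$. If $j<D$, then $h(V_j)\le D':=Ce^{CD}$. Also $d(g_mV_m)\ll1$ implies $h(V_m)\ll\|\T\|$. Let $\mathcal F$ be the set of rational subspaces $V\notin\Nul(\q)$ of dimension $i$ such that
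\[
h(V)\le D',\qquad\text{or}\qquad V\in\mathcal E_t\text{ and }h(V)\ll\|\T\| .
\]
By Lemma \ref{birth}, the remaining contribution of dimension $i$ to $\ah_t$ is at most a constant times
\[
\sum_{j>m-D}\beta_i(g_j)X_j
\ +\sum_{D\le j\le m-D}\beta_i(g_j)X_j\mathbf 1_{\{V_j\notin\mathcal E_t\}}
\ +\sum_{V\in\mathcal F}\frac1{d(G_t(z)V)} .
\]
The first sum has $L^{r_0}$-norm $O_D(1)$, because $X_j\ll_D1$ there. The second has integral $\ll e^{-cD}$, by \eqref{key}. By \eqref{J} and \eqref{logsum}, the third has integral
\[
\ll\sum_{V\in\mathcal F}\frac{\rho_{\T^\theta}(V)}{h(V)}
\ll\Theta(\T^\theta)+D'^{-c}+\sum_{V\notin\Nul(\q),\ h(V)\le D'}\rho_{\T^\theta}(V).
\]
The last sum is finite and is $O_D(1)$. It tends to $0$ as $t\to\infty$, since each of its subspaces has $\eps_p(V)>0$ for some $p$.

We have shown that $\ah_t\le Z_1+Z_2$, where $Z_1,Z_2\ge0$ and
\[
\|Z_1\|_{r_0}\ll_D1,\qquad\int Z_2\le C\,\Theta(\T^\theta)+Ce^{-cD}+E_D(t).
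\]
Here $C$ does not depend on $D$, and $E_D(t)$ is bounded and tends to $0$ as $t\to\infty$. Taking $D=1$ gives the first assertion. For the second, use
\[
\ah_t\mathbf 1_{\{\ah_t>R\}}\le2Z_1\mathbf 1_{\{Z_1>R/2\}}+2Z_2,
\]
and let $t$, $R$ and $D$ tend to infinity in this order. \qed

\section{Examples and counterexamples}

\subsection{Liouville forms}
Let $S=\{\infty\}$ and $\xi=\sum_{k\ge1}2^{-k!}$, and consider
\[
q=x_1x_2-\xi x_3^2\qquad\text{or}\qquad q=x_1x_2-\xi x_3x_4 .
\]
The partial sums $\xi_k$ have denominators $B_k=2^{k!}$, and $0<\xi-\xi_k\le2B_k^{-k-1}$. They give split approximations of every polynomial order, so \cite{EMM2,Kim,KO} do not apply.

Let $u/v$ be a reduced fraction with $v\ge1$. If $u/v=\xi_k$, then $|\xi-u/v|\ge v^{-k-1}$ and $k\ll\log 2v$. Otherwise take the least $k$ with $B_k^k\ge4v$. Then $B_k\ll v^2$ and $|\xi-u/v|\ge1/(2vB_k)$. In both cases
\[
|\xi-u/v|\gg\exp(-C\log^22v).
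\]
A rational form $Q$ that involves a monomial not present in $q$ is at distance $\gg1/H(Q)$ from $q$. Hence $\dist(q,Q)\gg\exp(-C\log^22H(Q))$ for all rational $Q$. By Corollary \ref{real}, formula \eqref{asym} holds for both forms.

\subsection{One split place}
Let $S=\{\infty,p\}$ and $q_\infty=x_1x_4-x_2x_3$, and let $q_p$ be isotropic but not split. Then $\q$ is irrational, $\Nul(\q)=\emptyset$ and $\delta_\infty(\q)=\infty$.

By Corollary \ref{Sadic}(4), formula \eqref{asym} holds in the range $T_p\ge(\log\|\T\|)^{2/\theta}$. However, if $0$ is interior to $\I$, the proof of Corollary \ref{Sadic}(3) shows that $\Nt(\T)/\|\T\|^2$ is unbounded when $T_p$ tends to infinity slowly enough. So in the theorem of \cite{HLM} it is not enough to assume that one place is non-split, unless the relative growth of the $T_p$ is restricted.

\end{document}
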